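\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Eigenvalues of large multiplicity]{Laplace eigenvalues of large multiplicity on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

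\begin{abstract}
We construct metrics on closed surfaces whose Laplace eigenvalues have large multiplicity. First, on a surface of Euler characteristic $\chi$, the first positive eigenvalue can have multiplicity at least a constant times $|\chi|^{2/3}$. A conjecture of Colin de Verdi\`ere predicts the order $|\chi|^{1/2}$, so it fails for all but finitely many surfaces, and not only by a constant factor. Second, on every closed surface, the sphere included, the $k$-th eigenvalue can have multiplicity at least $\lfloor (k-1)/2\rfloor$. Hence the classical linear upper bounds have the correct order in $k$. Both results are obtained by joining surfaces to a sphere through annuli of small capacity, which turns the question into one about the Green function of a Schr\"odinger operator on the sphere.
\end{abstract}

\subjclass[2020]{58J50, 35P15, 35J10}
\keywords{Laplace operator, multiplicity, Colin de Verdi\`ere conjecture, capacity, Schr\"odinger operator}

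\maketitle
\tableofcontents

\section{Introduction and statement of the results}
This paper concerns the largest possible multiplicity of a Laplace eigenvalue on a closed surface, as a function of the topology and of the index of the eigenvalue.

\medskip
\noindent\textit{\large Dependence on the topology.~}
Let $\Sigma$ be a closed connected surface of Euler characteristic $\chi$. For a smooth Riemannian metric $g$ on $\Sigma$, we list the eigenvalues of the Laplacian $\Delta_g$ as
\[0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots\nearrow\infty .\]
Let $m_k(\Sigma)$ be the supremum over all $g$ of the multiplicity of $\lambda_k$. Cheng \cite{Ch} showed that this number is finite. The work of Besson \cite{Be} and Nadirashvili \cite{Na} gives
\begin{equation}\label{upper}
m_k(\Sigma)\leq 2k-2\chi+5,
\end{equation}
and S\'evennec \cite{Se} proved that $m_1(\Sigma)\leq5-\chi$ when $\chi<0$.

The known examples are far from these bounds. Following Burger and Colbois \cite{BC}, Colbois and Colin de Verdi\`ere \cite{CC} constructed hyperbolic surfaces of every genus $\gamma\geq3$ on which $\lambda_1$ has multiplicity $\lfloor(1+\sqrt{8\gamma+1})/2\rfloor$. Colin de Verdi\`ere \cite{CdV1,CdV2} obtained Schr\"odinger operators whose second eigenvalue has multiplicity $\mathrm{Chr}(\Sigma)-1$, where $\mathrm{Chr}(\Sigma)$ is the chromatic number of the surface. He conjectured that this cannot be exceeded. For $\chi<0$, his conjecture implies
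\begin{equation}\label{conj}
m_1(\Sigma)\leq\mathrm{Chr}(\Sigma)-1=\Big\lfloor\frac{5+\sqrt{49-24\chi}}{2}\Big\rfloor .
\end{equation}
Fortier Bourque, Gruda-Mediavilla, Petri and Pineault \cite{FGPP} found two exceptions to \eqref{conj}, in genus $10$ and $17$. Their examples leave open the main content of the conjecture, namely whether $m_1(\Sigma)=O(|\chi|^{1/2})$. To our knowledge, no construction with a faster rate of growth was available. In the other direction, Letrouit and Machado \cite{LM} proved a sublinear bound for metrics of pinched negative curvature with injectivity radius bounded below.

We show that the predicted order is wrong.

\begin{thm}\label{genus}
Let $q$ be a prime and let $\Sigma$ be a closed connected surface, orientable or not, with $\chi\leq-12q^3$. Then $\Sigma$ carries a smooth Riemannian metric for which
\[\lambda_1=\lambda_2=\cdots=\lambda_{q^2}<\lambda_{q^2+1}.\]
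\end{thm}

Choosing $q$ as large as possible and using the prime number theorem, we obtain the following.

\begin{cor}\label{corgenus}
As $\chi\to-\infty$, we have
\[m_1(\Sigma)\geq(1-o(1))\Big(\frac{|\chi|}{12}\Big)^{2/3}.\]
In particular, Inequality \eqref{conj} holds for only finitely many surfaces, and it remains false if its right-hand side is multiplied by any constant.
\end{cor}

\noindent\textit{\large Dependence on the index.~}
Now fix $\Sigma$ and let $k$ grow. On the sphere, M.~and T.~Hoffmann-Ostenhof and Nadirashvili \cite{HHN} improved \eqref{upper} to $m_k(S^2)\leq2k-1$ for $k\geq2$; see \cite{BH} for a detailed account of such bounds. All of them are linear in $k$. On the other hand, the round metric only has multiplicities of order $\sqrt k$, and for any fixed metric the sharp remainder in the Weyl law gives the bound $O(\sqrt k)$. The question is whether this bound, or at least a bound $o(k)$, holds uniformly in the metric. We know of no earlier example that rules this out. The answer is negative.

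\begin{thm}\label{index}
For every $n\geq1$, every closed connected surface carries a smooth Riemannian metric for which
\[\lambda_{2n}<\lambda_{2n+1}=\cdots=\lambda_{3n}<\lambda_{3n+1}.\]
\end{thm}

If $k\geq5$ and $n=\lfloor(k-1)/2\rfloor$, then $2n+1\leq k\leq3n$. Together with \eqref{upper}, this determines the order of $m_k(\Sigma)$ in $k$.

\begin{cor}\label{corindex}
For every closed connected surface $\Sigma$ and every $k\geq1$,
\[\Big\lfloor\frac{k-1}{2}\Big\rfloor\leq m_k(\Sigma)\leq2k-2\chi+5.\]
\end{cor}

Using Theorem \ref{genus} when $k\leq q^2$ and Corollary \ref{corindex} otherwise, we can combine the two estimates.

\begin{cor}
There is an absolute constant $c>0$ such that $m_k(\Sigma)\geq c\,(k+|\chi|^{2/3})$ for every closed connected surface $\Sigma$ and every $k\geq1$.
\end{cor}

\noindent\textit{\large The method.~}
Our method has some resemblance to Hassannezhad's treatment of Schr\"odinger and weighted Laplace operators \cite{H}, which builds on \cite{Ko} and \cite{GNY}. There, an eigenvalue is studied through a measure that depends on the eigenvalue itself. The manifold is cut into disjoint capacitors adapted to this measure, and their energy is controlled by conformal invariance. Here we prescribe the capacitors, and then look for a measure that makes a given number an eigenvalue many times over. Capacities locate the eigenvalues only to leading order, so we also compute the next term. It is a matrix of values of a Green function on the sphere (Proposition \ref{real}), of the kind familiar from point interactions \cite{AGHH}. To pass from approximate to exact multiplicities, we use a topological form of Colin de Verdi\`ere's stability argument \cite{CdV1,CdV3}.

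Multiplicity $m$ imposes about $m^2/2$ equations. A surface modelled on a complete graph pays for them with a number of handles of the same order, which explains the square root in \eqref{conj}. Our surfaces obtain most of their parameters from the conformal factor instead. A planar patch with $2q$ necks supplies about $q^2$ parameters. It also creates a fixed interaction between its necks, which small changes of the parameters cannot remove. The main observation is that many patches can be made to create the \emph{same} interaction, which then has to be cancelled only once. We do this with the help of the affine plane over $\F_q$. For Theorem \ref{index} no handles are available, and the interaction is removed by a symmetry of quadrupoles placed along a line.

\begin{rem}
We do not determine the order of $m_1(\Sigma)$, which now lies between $|\chi|^{2/3}$ and $|\chi|$. Our metrics are very degenerate, and the results say nothing about metrics of constant curvature.
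\end{rem}

\section{Preliminaries and technical tools}
\noindent\textbf{Basic definitions.} Laplacians are nonnegative. We write $\Sym(m)$ for the real symmetric $m\times m$ matrices, normed by the largest absolute value of an entry. The \textit{index} of a quadratic form is the maximal dimension of a subspace on which it is negative definite, and its \textit{nullity} is the dimension of its kernel. If $g$ has area measure $\mu$, then the form
\[Q(u)=\int_\Sigma|\nabla u|^2-\int_\Sigma u^2d\mu,\qquad u\in H^1(\Sigma),\]
has index $s$ and nullity $n\geq1$ exactly when
\[\lambda_{s-1}<1=\lambda_s=\cdots=\lambda_{s+n-1}<\lambda_{s+n}.\]
The first integral depends only on the conformal class. Every smooth positive measure is the area measure of a metric in that class.

We use Brouwer's theorem in the following form. If $\Phi$ is a continuous map from the ball $\{\|X\|\leq r\}$ of $\Sym(m)$ to $\Sym(m)$, then
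\begin{equation}\label{brouwer}
\sup_{\|X\|\leq r}\|\Phi(X)-X\|\leq r\quad\Longrightarrow\quad\Phi\text{ has a zero.}
\end{equation}

\noindent\textbf{Green functions on the sphere.} We identify $S^2$ with $\C\cup\{\infty\}$ and put $E(z,w)=-\frac1{2\pi}\log|z-w|$. For a kernel $K$ and measures $\nu,\nu'$, we write $K\nu=\int K(\cdot,w)\,d\nu(w)$ and $K(\nu,\nu')=\int K\nu\,d\nu'$. The mass of $\nu$ is $|\nu|$.

Let $V\in C_c^\infty(\C)$ be nonnegative, with $v=\int V>0$. We regard $V$ also as a measure, and denote the scalar product of $L^2(V)$ by $\langle\cdot,\cdot\rangle_V$. Set
\begin{gather*}
E_1(z)=\frac1v\int E(z,\cdot)V,\qquad E_2=\frac1v\int E_1V,\\
E^V(z,w)=E(z,w)-E_1(z)-E_1(w)+E_2.
\end{gather*}
Thus $E^V(\cdot,w)$ solves $\Delta u=\delta_w-V/v$ on $S^2$ and has $V$-mean zero. The operator $T_V$ on $L^2(V)$ with kernel $E^V$ is the compression of the operator with kernel $E$ to functions of mean zero. Hence
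\begin{equation}\label{HS}
\|T_V\|\leq\|E\|_{L^2(V\otimes V)}.
\end{equation}
We call $V$ \textit{small} if $\|T_V\|\leq\frac14$. In that case, if $\bar u$ is the $V$-mean of $u$,
\begin{equation}\label{poincare}
\int(u-\bar u)^2V\leq\frac14\int_{S^2}|\nabla u|^2,\qquad u\in H^1(S^2).
\end{equation}
Indeed, $f=u-\bar u$ satisfies $\|f\|_V^2=\int\nabla u\cdot\nabla E^V(fV)\leq\|\nabla u\|_2\langle T_Vf,f\rangle_V^{1/2}$.

For small $V$, the Green function of the Schr\"odinger operator $\Delta-V$ is
\begin{equation}\label{green}
G_V(z,w)=-\frac1v+E^V(z,w)+\big\langle(I-T_V)^{-1}E^V(\cdot,z),E^V(\cdot,w)\big\rangle_V .
\end{equation}
To check this, note that $\varphi=G_V\nu+|\nu|/v$ equals $(I-T_V)^{-1}E^V\nu$ in $L^2(V)$, so that
\begin{equation}\label{phi}
\Delta\varphi=\nu+V\varphi-|\nu|V/v,\qquad\int\varphi V=0 .
\end{equation}
Formula \eqref{green} shows that $G_V-E$ is smooth on $(\C\setminus\supp V)^2$. We shall expand its last term by means of
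\begin{equation}\label{neumann}
\big|\langle(I-T_V)^{-1}e,e'\rangle_V-\langle e,e'\rangle_V\big|\leq2\|T_V\|\,\|e\|_V\|e'\|_V.
\end{equation}

\begin{defn}
A \emph{configuration} consists of a small potential $V$ and nonzero positive measures $\nu_1,\dots,\nu_m$ with finite, pairwise disjoint supports in $\C\setminus\supp V$. Its \emph{matrix} $\Gamma\in\Sym(m)$ is given by $\Gamma_{ii}=0$ and $\Gamma_{ij}=G_V(\nu_i,\nu_j)$ for $i\neq j$. In a \emph{continuous family} of configurations, the atoms have fixed positions and continuous positive weights, and $V$ varies continuously in $C^\infty$ with support in a fixed compact set containing no atom.
\end{defn}

\noindent\textbf{From configurations to metrics.} The next proposition is the common tool in both proofs. Note that the topology depends on the number of atoms, but not on $V$.

\begin{prop}\label{real}
Consider a continuous family of configurations $(V,\nu_1,\dots,\nu_m)$ with $N$ atoms in total and matrices $\Gamma(\theta)$, where $\theta$ ranges over a compact set $B$. Let $d:B\to\R^m$ be continuous. Let $\Sigma$ be the connected sum of the orientable surface of genus $N-m$ and any closed connected surface $\Sigma'$. Then for every $\delta>0$ there are a continuous map $A:B\to\Sym(m)$ and smooth metrics $g_\theta$ on $\Sigma$ such that, for all $\theta\in B$,
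\begin{enumerate}[(i)]
\item $\|A(\theta)-(\diag d(\theta)-\Gamma(\theta))\|\leq\delta$;
\item the form $Q$ of $g_\theta$ has the same nullity as $A(\theta)$, and its index exceeds that of $A(\theta)$ by one.
\end{enumerate}
\end{prop}

We first isolate the algebraic part of the proof.

\begin{lemma}\label{schur}
Let $\mu=\mu_0+\dots+\mu_m$ be a sum of linearly independent smooth nonnegative measures on $\Sigma$, of masses $M_i$. Let $\ell_iu$ be the $\mu_i$-mean of $u$. Assume that
\[\cP(u)=\int_\Sigma|\nabla u|^2-\sum_{i=0}^m\int(u-\ell_iu)^2d\mu_i\]
is coercive on $H^1(\Sigma)/\R$. Let $R$ be the Gram matrix of the functionals $\ell_i-\ell_0$, $1\leq i\leq m$, for the norm dual to $\cP^{1/2}$, and put
\[A_{ij}=\frac{\delta_{ij}}{M_i}+\frac1{M_0}-R_{ij}.\]
Then $Q$ has the same nullity as $A$, and its index exceeds that of $A$ by one.
\end{lemma}

\begin{proof}
We have $Q(u)=\cP(u)-\sum_{i\geq0}M_i(\ell_iu)^2$ and $Q(1)<0$. The $Q$-orthogonal complement of the constants is $\{\sum_{i\geq0}M_i\ell_iu=0\}$, which we identify with $H^1(\Sigma)/\R$. On it, $Q(u)=\cP(u)-\xi^{\mathsf T}K\xi$, where $\xi_i=\ell_iu-\ell_0u$ and
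\[K_{ij}=M_i\delta_{ij}-\frac{M_iM_j}{|\mu|},\qquad(K^{-1})_{ij}=\frac{\delta_{ij}}{M_i}+\frac1{M_0}.\]
The form $Q$ is positive definite on $\{\xi=0\}$. On the $\cP$-orthogonal complement of this subspace, it equals $\xi^{\mathsf T}(R^{-1}-K)\xi$. Diagonalizing the positive definite matrices $R^{-1}$ and $K$ simultaneously, we see that $R^{-1}-K$ and $K^{-1}-R=A$ have the same index and nullity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
Conjugating by the matrix $\diag(|\nu_i|)$ reduces the statement to the case $|\nu_i|=1$. Let $w_p$ be the weight of the atom $p$. We introduce a small parameter $\kappa>0$. All estimates below are uniform in $\theta$.

\smallskip
\textbf{Step 1. The surface.} Let $S_0=S^2$ and $S_1=\Sigma'$, and let $S_2,\dots,S_m$ be further spheres, all with fixed conformal structures. For each atom $p$ of $\nu_i$, choose a point $p'\in S_i$. We take these points distinct and in a single conformal chart of $S_i$, and let $z'$ be the coordinate of that chart centred at $p'$. Fix $r_0$ so that the discs $\{|z-p|<2r_0\}$ and $\{|z'|<2r_0\}$ are pairwise disjoint and avoid the supports of the potentials. For $i\geq1$, fix a smooth probability measure $\rho_i$ on $S_i$ that vanishes on these discs.

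Remove the discs of radius
\[r_p=\exp\big(-\pi/(\kappa w_p)\big)\leq e^{-\pi/\kappa}\]
around $p$ and $p'$, and call the remaining pieces $\Omega_0,\dots,\Omega_m$. Glue them by $(z-p)z'=r_p^2$. This gives a conformal structure on $\Sigma$. The annuli $\{r_p<|z-p|<r_0\}$ are disjoint, and each has capacity $2\pi/\log(r_0/r_p)=O(\kappa)$. Put
\[\mu_0=V,\qquad\mu_i=M_i\rho_i,\qquad M_i=(\kappa^{-1}+s_i)^{-1}\quad(i\geq1),\]
where the continuous functions $s_i(\theta)$ do not depend on $\kappa$ and are chosen in Step 3.

For $u\in H^1(\Omega_i)$ let $\cP_i(u)=\int_{\Omega_i}|\nabla u|^2-\int(u-\ell_iu)^2d\mu_i$. The harmonic extension of $u$ to a removed disc of radius $r$ has at most twice the energy of $u$ on the adjacent annulus of radii $r$ and $2r$. Indeed, for the $n$-th Fourier mode the ratio is at most $(4^n+1)/(4^n-1)$. Apply \eqref{poincare} to the extended function when $i=0$. When $i\geq1$, use the Poincar\'e inequality of $S_i$ and $M_i=O(\kappa)$. For small $\kappa$, we get
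\[\frac14\int_{\Omega_i}|\nabla u|^2\leq\cP_i(u)\leq\int_{\Omega_i}|\nabla u|^2 .\]
Therefore $\cP=\sum\cP_i$ defines a Hilbert norm $\|\cdot\|$ on $\cB=\bigoplus_i H^1(\Omega_i)/\R$, and $\cB_0=H^1(\Sigma)/\R$ is a closed subspace of $\cB$.

\smallskip
\textbf{Step 2. Approximate solutions.} For $i\geq1$, let $\varphi_i=G_V\nu_i+1/v$ on $S_0$. Let $h_i$ be the solution on $S_i$ of
\[\Delta h_i=\rho_i-\sum_{p\in\supp\nu_i}w_p\delta_{p'},\qquad\ell_ih_i=0.\]
If $p$ is an atom of $\nu_i$, then the functions
\begin{equation}\label{regular}
\varphi_i+\frac{w_p}{2\pi}\log|z-p|,\qquad h_i-\frac{w_p}{2\pi}\log|z'|,\qquad\varphi_j\quad(j\neq i)
\end{equation}
are harmonic and uniformly bounded in $C^1$ on the discs of radius $r_0$ around $p$ or $p'$. Let $Y_i\in\cB$ be equal to $\varphi_i$ on $\Omega_0$, to $h_i$ on $\Omega_i$, and to zero on the other pieces. By \eqref{regular}, $\|Y_i\|=O(\kappa^{-1/2})$.

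Let $[u]_p$ be the mean of $u$ over the gluing circle at $p$. Green's formula and \eqref{phi} give, for $u$ in $H^1(\Omega_0)$ and $H^1(\Omega_i)$ respectively,
\begin{align}
\cP_0(\varphi_i,u)&=\sum_{p\in\supp\nu_i}w_p[u]_p-\ell_0u+O(\kappa)\|u\|,\label{gr0}\\
\cP_i(h_i,u)&=\ell_iu-\sum_{p\in\supp\nu_i}w_p[u]_p+O(\kappa)\|u\|.\label{gri}
\end{align}
Here the sums come from the logarithmic poles. The boundary term of a harmonic function in \eqref{regular} equals, up to sign, its Dirichlet product over the removed disc with the harmonic extension of $u$. It is therefore $O(r_p)\|u\|$. The only other error is $M_i\int h_i(u-\ell_iu)\,d\rho_i=O(\kappa)\|u\|$. Adding the two identities, we obtain
\begin{equation}\label{riesz}
\cP(Y_i,u)=\ell_iu-\ell_0u+O(\kappa)\|u\|,\qquad u\in\cB_0 .
\end{equation}

On the gluing circle at an atom of $\nu_i$, the logarithmic parts of $\varphi_i$ and $h_i$ equal $1/(2\kappa)$ and $-1/(2\kappa)$. Insert $\varphi_j$ in \eqref{gr0} and $h_i$ in \eqref{gri}, and use the mean value property. This gives
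\begin{equation}\label{gram}
\cP(Y_i,Y_j)=
\begin{cases}
\Gamma_{ij}+1/v+O(\sqrt\kappa),&i\neq j,\\
1/\kappa+b_i(\theta)+O(\sqrt\kappa),&i=j,
\end{cases}
\end{equation}
where $b_i$ is continuous and depends neither on $\kappa$ nor on the $s_j$.

Finally, $Y_i$ is close to $\cB_0$. Represent it on $\Omega_i$ by $h_i+1/\kappa$. Its jump across each gluing circle is then a bounded constant plus a function of the angle with $C^1$ norm $O(r_p)$. Remove the constant with a multiple of the capacitary potential of $\{r_p<|z-p|<r_0\}$. Remove the rest with a function supported in $\{r_p\leq|z-p|\leq2r_p\}$. These corrections have energy $O(\kappa)$ and $O(r_p^2)$, so
\begin{equation}\label{dist}
\operatorname{dist}(Y_i,\cB_0)^2=O(\kappa).
\end{equation}

\textbf{Step 3. Conclusion.} Let $Y_i'$ be the orthogonal projection of $Y_i$ onto $\cB_0$. By \eqref{riesz}, the vector of $\cB_0$ representing $\ell_i-\ell_0$ is within $O(\kappa)$ of $Y_i'$. With \eqref{dist}, this yields
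\[R_{ij}=\cP(Y_i',Y_j')+O(\sqrt\kappa)=\cP(Y_i,Y_j)+O(\sqrt\kappa).\]
Choose $s_i=d_i+b_i-1/v$. By \eqref{gram}, the matrix of Lemma \ref{schur} is $\diag d-\Gamma+O(\sqrt\kappa)$. Fix $\kappa$ so that the error is at most $\delta/2$.

It remains to make the measure positive. The conformal structures for different $\theta$ differ only in the lengths of the necks. Stretching the necks, we view them as a continuous family on one smooth surface. Replace $\mu_0$ by $\mu_0+t\sigma$, where $\sigma$ is a fixed smooth positive measure on $\Sigma$. The form $\cP$ and the functionals $\ell_i$ depend continuously in norm on $(\theta,t)$. So for some $t>0$ and all $\theta$, the form $\cP$ is still coercive and the matrix $A(\theta)$ of Lemma \ref{schur} satisfies (i). Let $g_\theta$ be the conformal metric with area measure $\sum\mu_i$. Then (ii) follows from Lemma \ref{schur}.
\end{proof}

\noindent\textbf{Varying the potential.} The following lemma provides the free parameters.

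\begin{lemma}\label{dual}
Let $c_1,\dots,c_n\in\C$ be distinct. Suppose that either $f_l=E(\cdot,c_l)$ for all $l$, or $f_l=\re\big(b(z-c_l)^{-2}\big)$ for all $l$, with $b\neq0$. Let $U$ be a nonempty open set containing no $c_l$. Then there are $\omega_{ll'}\in C_c^\infty(U)$, $l<l'$, such that $\omega_{ll'}$ is orthogonal in $L^2(\C)$ to $1$, to every $f_j$, and to every product $f_jf_{j'}$ with $j<j'$, except that $\int\omega_{ll'}f_lf_{l'}=1$.
\end{lemma}

\begin{proof}
It suffices to show that $1$, the $f_j$, and the $f_jf_{j'}$ with $j<j'$ are linearly independent on $U$. By analyticity, a linear relation on $U$ holds on $\C\setminus\{c_1,\dots,c_n\}$. Fix $l$, and translate so that $c_l=0$. The relation reads $f_lh=k$, where $h$ is a linear combination of $1$ and the $f_j$ with $j\neq l$, and $k$ is real analytic near $0$.

Suppose that $h\not\equiv0$. In the first case, restriction to a suitable ray expresses $\log t$ as a quotient of functions analytic at $t=0$, which is impossible. In the second case, $\re(b\bar z^2)\,h=|z|^4k$. Comparing terms of lowest order, the irreducible real polynomial $|z|^2$ divides a product of two nonzero homogeneous harmonic polynomials. This is also impossible, as it divides no such polynomial. So $h\equiv0$. Since the $f_j$ have distinct singularities, all coefficients of $h$ vanish. This holds for every $l$, so the relation is trivial.
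\end{proof}

\section{Multiplicity of the first eigenvalue}
In this section we prove Theorem \ref{genus}. By Proposition \ref{real}, we need a family of configurations with $m=q^2$ measures and $O(q^3)$ atoms whose matrices surround zero.

We index the measures by the points $i=(x,y)$ of $\F_q^2$, and order $\F_q$ as $0,1,\dots,q-1$. A pair of distinct points is \textit{aligned} if they lie in the same row or column, and \textit{skew} otherwise. Let $\cL\subset\Sym(m)$ be the space of matrices with zero diagonal whose skew entries have the form
\begin{equation}\label{Lform}
Z_{(x,y),(x',y')}=T(x,x')+U(y,y'),\qquad T,U\text{ symmetric}.
\end{equation}
The aligned entries are arbitrary. Let $\mathcal F$ be the family, with each type listed separately, of
\begin{enumerate}[(a)]
\item the unions of two columns;
\item the unions of two rows;
\item the affine lines that are neither rows nor columns;
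\item the aligned pairs.
\end{enumerate}
The sizes of the sets add up to $q^2(q-1)$ for each of (a), (b), (c), and to $2q^2(q-1)$ for (d). For $S\subset\F_q^2$, let $\Pi_S$ have entry $1$ at $(i,j)$ when $i,j$ are distinct points of $S$, and $0$ elsewhere. Put $J=\Pi_{\F_q^2}\in\cL$.

\begin{lemma}\label{design}
There are linear functionals $t_S:\cL\to\R$, $S\in\mathcal F$, such that $t_S(J)>0$ for all $S$ and
\[Z=\sum_{S\in\mathcal F}t_S(Z)\,\Pi_S\qquad\text{for all }Z\in\cL.\]
\end{lemma}

\begin{proof}
A skew pair lies in exactly one set of each of the types (a), (b), (c). An aligned pair lies in $q$ sets of types (a) and (b) together, in none of type (c), and in one of type (d). By \eqref{Lform}, the matrices $\Pi_S$ of types (a), (b), (d) span $\cL$. Moreover $J=\sum t_S\Pi_S$, with $t_S=1/(2q)$ for types (a) and (b), $t_S=1-1/q$ for type (c), and $t_S=1/2$ for type (d). Complete $J$ to a basis of $\cL$, represent each of the other basis vectors in any way, and extend linearly.
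\end{proof}

Since $\cL$ contains every matrix supported on aligned pairs, we can choose a space $\cM$ of matrices supported on skew pairs such that
\[\Sym(m)=\{\text{diagonal matrices}\}\oplus\cL\oplus\cM.\]
Let $\pi_\cL$ and $\pi_\cM$ be the corresponding projections. We next use the potential to control the component in $\cM$, which has dimension of order $q^4$.

\begin{lemma}\label{patches}
There is a neighbourhood of $0$ in $\cM$ with the following property. For all small $\eps>0$, there is a continuous family of configurations with $q^2(q-1)$ atoms, parametrized by $\Theta$ in this neighbourhood, whose matrices $\Gamma^0(\Theta)$ satisfy
\begin{equation}\label{patchest}
\pi_\cM\Gamma^0(\Theta)=\tau\Theta+o(\tau),\qquad\Gamma^0(\Theta)=-\frac{(q-1)^2}{v}J+O(L)
\end{equation}
uniformly as $\eps\to0$. Here $\tau=\sqrt\eps$, $L=\log(1/\eps)$ and $v=\tau\big(\binom q2+L\big)$.
\end{lemma}

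\begin{proof}
Let
\[a_x=e^{2\pi\ii(x+1/4)/q},\qquad b_x=\overline{a_x},\qquad x\in\F_q.\]
These are $2q$ distinct points of the unit circle. Write $f_c=E(\cdot,c)$. Fix a smooth radial function $W_0\geq0$ of integral $1$, positive exactly on the annulus $\{2<|\zeta|<3\}$. By Lemma \ref{dual}, there are functions $\omega_{xx'}$ with compact support in this annulus, orthogonal to $1$ and to all $f_{a_u}$ and $f_{b_u}$, such that
\[\int\omega_{xx'}f_{a_u}f_{b_{u'}}=\delta_{xu}\delta_{x'u'}.\]

We use one patch for each pair of rows $\alpha=\{y<y'\}$, and one additional patch $\alpha=*$. Fix distinct centres $p_\alpha\in\C$. The patch $\alpha$ is the disc $|\zeta|\leq3$ in the coordinate $z=p_\alpha+\eps\zeta$. Set
\[W_{\{y<y'\}}=W_0+\sum_{x\neq x'}\Theta_{(x,y),(x',y')}\,\omega_{xx'},\qquad W_*=LW_0.\]
These functions are nonnegative when $\Theta$ lies in a neighbourhood of $0$ independent of $\eps$. Let $V$ equal $\tau\eps^{-2}W_\alpha(\zeta)$ on the patch $\alpha$, and zero outside the patches. Its integral is $v$. By \eqref{HS},
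\begin{equation}\label{Tnorm}
\|T_V\|=O(vL)=O(\tau L^2),
\end{equation}
so $V$ is small. The measure $\nu_{(x,y)}$ has one atom of weight $1$ in each patch $\alpha$ containing $y$. This atom is at $\zeta=a_x$ if $y=\min\alpha$, and at $\zeta=b_x$ if $y=\max\alpha$. Thus $|\nu_i|=q-1$.

Let $i=(x,y)$. Define $\phi_i^\alpha=f_c$ if $\nu_i$ has an atom at $\zeta=c$ in the patch $\alpha$, and $\phi_i^\alpha=0$ otherwise. On that patch,
\begin{equation}\label{onpatch}
E\nu_i=\phi_i^\alpha(\zeta)+c_{\alpha,y}+O(\eps),
\end{equation}
where
\[c_{\alpha,y}=\frac L{2\pi}1_{y\in\alpha}+\sum_{\beta\ni y,\ \beta\neq\alpha}E(p_\alpha,p_\beta)=O(L).\]
Since $W_0$ is radial and $\omega_{xx'}$ is orthogonal to the $f_c$,
\begin{equation}\label{linear}
\int W_\alpha\phi_i^\alpha\quad\text{does not depend on }x.
\end{equation}
It follows that $\int E_1\,d\nu_i=v^{-1}\int(E\nu_i)V$ is $O(L)$, and equals a function of $y$ up to an error $O(\eps)$. Also $E_2=O(L)$.

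Now let $i=(x,y)$ and $j=(x',y')$ be a skew pair with $y<y'$. The only patch containing atoms of both $\nu_i$ and $\nu_j$ is $\{y,y'\}$. By \eqref{onpatch} and the definition of $E^V$,
\begin{equation}\label{order0}
E^V(\nu_i,\nu_j)=E(a_x,b_{x'})+U_0(y,y')+O(\eps).
\end{equation}
Here and below, $U_0$ and $U_1$ may depend on $\eps$ and $\Theta$, but not on $x$ or $x'$.

Next put
\[e_i=E^V\nu_i=E\nu_i-(q-1)E_1-\int E_1\,d\nu_i+(q-1)E_2 .\]
On the patch $\alpha$ we have $e_i=\phi_i^\alpha+\psi_{\alpha,y}+O(\eps)$, where $\psi_{\alpha,y}=O(L)$ is a constant depending on $\alpha$ and $y$, minus $(q-1)E_1$. If $\alpha\neq*$, the patch carries a fraction $O(1/L)$ of the mass of $V$. So $E_1$, and hence $\psi_{\alpha,y}$, has oscillation $O(1/L)$ on it. This is the purpose of the additional patch.

We expand $\langle e_i,e_j\rangle_V=\tau\sum_\alpha\int W_\alpha e_ie_j$. The terms $\int W_\alpha\psi_{\alpha,y}\psi_{\alpha,y'}$ do not depend on $x,x'$. The mixed terms vanish for $\alpha=*$. For $\alpha\neq*$, \eqref{linear} shows that they do not depend on $x,x'$, up to an error $O(1/L)$. The product $\phi_i^\alpha\phi_j^\alpha$ vanishes unless $\alpha=\{y,y'\}$. Therefore
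\begin{equation}\label{order1}
\langle e_i,e_j\rangle_V=\tau\int W_0f_{a_x}f_{b_{x'}}+\tau\Theta_{ij}+U_1(y,y')+o(\tau).
\end{equation}
Moreover $\|e_i\|_V^2=O(\tau L^3)$. By \eqref{Tnorm}, the error in \eqref{neumann} is $O(\tau^2L^5)=o(\tau)$.

Complex conjugation exchanges $a_x$ with $b_x$ and preserves $W_0$. Hence
\[T(x,x')=E(a_x,b_{x'})+\tau\int W_0f_{a_x}f_{b_{x'}}\]
is symmetric. It is also the same for every patch. By \eqref{green}, \eqref{order0} and \eqref{order1}, the skew entries of $\Gamma^0(\Theta)-\tau\Theta$ are within $o(\tau)$ of the form \eqref{Lform}. This proves the first estimate in \eqref{patchest}. The second follows from \eqref{green}, because $E^V(\nu_i,\nu_j)=O(L)$ for all $i\neq j$ and $\|e_i\|_V=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}]
Write $X\in\Sym(m)$ as $X=D-Z-\Theta$, with $D$ diagonal, $Z\in\cL$ and $\Theta\in\cM$. Fix $r>0$ so that $\Theta$ lies in the neighbourhood of Lemma \ref{patches} whenever $\|X\|\leq r$. Define
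\[\hat t_S(X)=t_S\big(\tau Z-\pi_\cL\Gamma^0(\Theta)\big)=\frac{(q-1)^2}v\,t_S(J)+O(L).\]
Since $vL\to0$, we can fix $\eps$ so that, for all $\|X\|\leq r$ and $S\in\mathcal F$,
\begin{equation}\label{fixeps}
\hat t_S(X)>0,\qquad\|\pi_\cM\Gamma^0(\Theta)-\tau\Theta\|\leq\tau r/3 .
\end{equation}

We now cancel the component in $\cL$ by adding tight clusters of light atoms. Choose distinct points $z_S$, $S\in\mathcal F$, outside the patches, and distinct complex numbers $\zeta_i$, $i\in\F_q^2$. Let $\eta>0$ be small. For every $S\in\mathcal F$ and $i\in S$, add to $\nu_i$ an atom at $z_S+\eta\zeta_i$ of weight
\[w_S=\Big(\frac{2\pi\,\hat t_S(X)}{\log(1/\eta)}\Big)^{1/2}.\]
Call the matrix of the new configuration $\Gamma(X)$. The function $G_V-E$ is locally bounded, and $w_S\to0$ as $\eta\to0$. So two atoms of the cluster at $z_S$ contribute $\hat t_S(X)+o(1)$, and every other pair involving a new atom contributes $o(1)$. By Lemma \ref{design},
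\[\Gamma(X)\longrightarrow\Gamma^0(\Theta)+\sum_S\hat t_S(X)\Pi_S=\tau Z+\pi_\cM\Gamma^0(\Theta)\]
uniformly in $X$. Fix $\eta$ so that the difference is at most $\tau r/3$.

The total number of atoms is $N=6q^2(q-1)$, so $N-m=6q^3-7q^2$. Every closed connected surface with $\chi\leq-12q^3$ is therefore a connected sum of the kind allowed in Proposition \ref{real}. Apply that proposition with $\diag d=\tau D$ and $\delta=\tau r/3$. Together with \eqref{fixeps}, it gives
\[\|A(X)-\tau X\|\leq\tau r\qquad\text{for }\|X\|\leq r.\]
By \eqref{brouwer}, $A(X)=0$ for some $X$. The form $Q$ of the corresponding metric has index $1$ and nullity $q^2$, which proves the theorem.
\end{proof}

\section{Multiplicity of higher eigenvalues}
In this section we prove Theorem \ref{index}. Each measure now has a single atom, so no handle is created. The atoms are grouped in triples that act as quadrupoles. Put $a=e^{\ii\pi/8}$, so that $a^4=\ii$, and let
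\[f_l(z)=\frac{d^2}{ds^2}\Big|_{s=0}E(z,l+sa)=\frac1{2\pi}\re\frac{a^2}{(z-l)^2},\qquad l=1,\dots,n.\]
For a nonzero $W\geq0$ with compact support avoiding $1,\dots,n$, set
\[C_{ll'}(W)=\int Wf_lf_{l'}-\frac{\int Wf_l\int Wf_{l'}}{\int W}.\]
A conformal factor has to be positive, so we need a nonnegative $W$ for which the $f_l$ are almost orthogonal. The computation below is a form of the fact that the Beurling transform is an isometry \cite{Ah}. Let $U=\{|z-2\ii|<1\}$.

\begin{lemma}\label{orth}
For every $\delta>0$ there is a nonnegative $W_0\in C_c^\infty(\C\setminus\{1,\dots,n\})$, equal to $1$ on $U$, such that $|C_{ll'}(W_0)|<\delta$ for all $l\neq l'$.
\end{lemma}

\begin{proof}
Let $\Omega=\{|z|<R:\ |z-j|>\rho\text{ for }j=1,\dots,n\}$. By approximation in $L^1(\Omega)$, it is enough to show that $C_{ll'}(1_\Omega)\to0$ as $\rho\to0$ and $R\to\infty$. We have
\[8\pi^2f_lf_{l'}=\re\frac{\ii}{(z-l)^2(z-l')^2}+\re\frac1{(z-l)^2(\bar z-l')^2}.\]
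Since $\Omega$ is invariant under conjugation, $\int_\Omega(z-l)^{-2}(z-l')^{-2}$ is real. So the first term has integral zero.

The second term is $\re\partial_{\bar z}F$, where $F=-(z-l)^{-2}(\bar z-l')^{-1}$, and
\[\int_\Omega\partial_{\bar z}F=\frac1{2\ii}\int_{\partial\Omega}F\,dz.\]
On the circle around $l$, the function $F$ is a series in $(z-l)^{-2}(\bar z-l)^k$, $k\geq0$. On the circle around $l'$, it is a series in $(z-l')^k(\bar z-l')^{-1}$, $k\geq0$. Each of these monomials has contour integral zero. The other small circles contribute $O(\rho)$, and the large circle contributes $O(R^{-2})$. Hence $\int_\Omega f_lf_{l'}\to0$.

Finally, $f_l$ has integral zero on the annulus $\rho<|z-l|<\frac12$. Thus $\int_\Omega f_l=O(\log R)$, while the area of $\Omega$ is comparable to $R^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{index}]
We first choose the potential. Let $\omega_{ll'}\in C_c^\infty(U)$ be given by Lemma \ref{dual}. Write $X\in\Sym(n)$ as $X=D-\Theta$, where $D$ is diagonal and $\Theta$ has zero diagonal. Fix $r>0$ so that $|\sum_{l<l'}\Theta_{ll'}\omega_{ll'}|\leq1$ whenever $\|X\|\leq r$. Take $W_0$ from Lemma \ref{orth} with $\delta=r/4$, and put
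\[W=W_0+\sum_{l<l'}\Theta_{ll'}\omega_{ll'}\geq0,\qquad V=\tau W.\]
Then $C_{ll'}(W)=C_{ll'}(W_0)+\Theta_{ll'}$ for $l\neq l'$. By \eqref{HS}, $\|T_V\|=O(\tau)$, so $V$ is small when $\tau$ is.

Near a point $(l,l')\in\C^2$, let $H=G_V$ if $l\neq l'$ and $H=G_V-E$ if $l=l'$. This is a smooth function. Define $\Xi=\Xi(\Theta)\in\Sym(n)$ by
\[\Xi_{ll'}=\frac{\partial^4}{\partial s^2\partial t^2}\Big|_{s=t=0}H(l+sa,l'+ta).\]
For $l\neq l'$, we differentiate \eqref{green}. The terms depending on at most one variable disappear. The term $E$ gives a multiple of $\re\big(a^4(l-l')^{-4}\big)$, which is zero. The second derivative of $E^V(\cdot,l+sa)$ at $s=0$ is $f_l$ minus its $W$-mean. By \eqref{neumann},
\[\Xi_{ll'}=\tau C_{ll'}(W)+O(\tau^2),\qquad l\neq l'.\]
Put $s_l=\Xi_{ll}+\tau D_{ll}$. We can then fix $\tau>0$ so that
\begin{equation}\label{xi}
\|\diag s-\Xi-\tau X\|\leq\tau r/2\qquad\text{for }\|X\|\leq r.
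\end{equation}

Next we choose the measures. They are the $3n$ unit point masses at $l-\eta a$, $l$ and $l+\eta a$, for $l=1,\dots,n$, where $\eta>0$ is small. Let $\Gamma$ be the matrix of this configuration. Put $\Lambda=\frac1{2\pi}\log\frac1\eta$ and $\beta=\frac{\log2}{2\pi}$, and consider
\[K=-\Lambda\begin{pmatrix}1&1&1\\1&1&1\\1&1&1\end{pmatrix}-\beta\begin{pmatrix}1&0&-1\\0&0&0\\-1&0&1\end{pmatrix}.\]
The off-diagonal entries of $K$ are the values of $-E$ between the points of one triple. So we can choose $d$, continuously in $X$, such that
\begin{equation}\label{blocks}
\diag d-\Gamma=\bigoplus_{l=1}^n\Big(K+\diag\big(0,\tfrac14\eta^4s_l,0\big)\Big)-\big(H(p,p')\big)_{p,p'},
\end{equation}
where $p$ and $p'$ run over all $3n$ atoms.

In each triple we use the basis
\[\mathbf q=\eta^{-2}(1,-2,1),\qquad\mathbf p=(1,0,-1),\qquad\mathbf m=\Lambda^{-1/2}(0,1,0).\]
In this basis, the quadratic form $K$ has matrix $\diag(0,-4\beta,-1)$. Applied to a smooth function, $\mathbf q$ tends to the second derivative in the direction $a$ as $\eta\to0$, while $\mathbf p$ and $\mathbf m$ tend to zero. Hence, in these bases, the form \eqref{blocks} converges uniformly in $X$ to
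\[(\diag s-\Xi)\oplus(-4\beta I_n)\oplus(-I_n).\]

Here $N=m=3n$, so Proposition \ref{real} applies to every closed connected surface. Take first $\eta$ and then $\delta$ small enough. Then the matrix $A(X)$ of that proposition, written in the above bases, is as close as we wish to this limit. In particular, it is negative definite on the $2n$-dimensional span of the vectors $\mathbf p$ and $\mathbf m$. Let $\Phi(X)\in\Sym(n)$ be the Schur complement of this block. It is continuous in $X$, and by \eqref{xi} we can ensure that $\|\Phi(X)-\tau X\|\leq\tau r$.

By \eqref{brouwer}, $\Phi(X)=0$ for some $X$. For this $X$, the matrix $A(X)$ has index $2n$ and nullity $n$. The form $Q$ of the corresponding metric therefore has index $2n+1$ and nullity $n$, as required.
\end{proof}

\end{document}
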